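\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\TL}{\mathcal{TL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Artin groups inside generalized Temperley--Lieb algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using the canonical basis of the generalized Temperley--Lieb algebra, we show that every Artin group of extra-large type embeds in the group of units of its Hecke algebra and is residually finite.
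\end{abstract}

\maketitle

\section*{Introduction}

The Artin group $A$ of a Coxeter system $(W,S)$ has a generator $\sigma_s$ for each $s\in S$, and its defining relations are the braid relations of $W$. Following Appel and Schupp \cite{AS}, one says that $A$ is of \emph{large type} if the order $m(s,t)$ of $st$ is at least $3$ whenever $s\ne t$, and of \emph{extra-large type} if it is always at least $4$. The value $\infty$ is allowed.

The braid relations also hold in the Hecke algebra $\HH$ of $W$. Thus $A$ maps to the group of units of $\HH$, and from there to the units of the generalized Temperley--Lieb algebra, the quotient of $\HH$ studied by Fan \cite{Fan} and Graham \cite{Gra}. For braid groups, this is the representation behind the Jones polynomial \cite{Jon}.

This paper addresses two old questions: is the map from $A$ to $\HH$ injective, and is $A$ residually finite? We answer both affirmatively for all Artin groups of extra-large type. Theorem \ref{main} shows that even the map to the Temperley--Lieb quotient is injective, and Theorem \ref{rf} shows that every standard parabolic subgroup is separable. Both theorems extend to groups of large type in which no three generators carry the labels $3,3,m$ with $m$ finite.

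Injectivity was proved in rank two by Squier \cite{Squ} and by Lehrer and Xi \cite{LX}, who also treated the case where all labels are infinite. Sentinelli \cite{Sen} proved it for right-angled groups. The much smaller Burau representation is unfaithful already in affine type $A_3$ \cite{BQ}.

Residual finiteness is known for groups of spherical type, which are linear \cite{CW,Dig}, and for even groups of FC type \cite{BMP}. The results closest to ours are those of Jankiewicz \cite{Jan1,Jan2}, for many groups with three generators and for certain groups of higher rank that split over free groups, and of Goldman \cite{Gol}, for a class of groups with triangle-free presentation graph. Mangioni and Sisto \cite{MS} proved that most groups of large hyperbolic type are Hopfian, and they obtained residual finiteness on the assumption that certain hyperbolic groups are residually finite. To our knowledge, both of our questions were open in extra-large type.

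We work in the setting of Green and Losonczy \cite{GL2}. They showed that when the fully commutative elements are compatible with the Kazhdan--Lusztig cells, the quotient map takes each Kazhdan--Lusztig basis element either to a canonical basis element or to zero. We use this to compute the images of elements of $A$. In large type the canonical basis is indexed by the vertices of a tree, found by Lusztig \cite{Lus}. As the syllables of a word are applied, we follow a single nonzero coefficient out along this tree. The only possible cancellation takes place in rank two, where we control it by positivity and the bar involution.

We also deduce that these groups are Hopfian, and that their pure Artin groups are residually torsion-free nilpotent and bi-orderable. We do not prove linearity, and we do not settle either question for arbitrary Artin groups.

\section{Hecke algebras and Artin groups}

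\subsection{Kazhdan--Lusztig bases}

Let $X$ be a Coxeter graph with finite vertex set $S$ and labels $m(s,t)$, and let $W$ be its Coxeter group, with identity $e$. Put $\A=\Z[v,v^{-1}]$, $q=v^2$ and $\delta=v+v^{-1}$. A bar denotes the involution $v\mapsto v^{-1}$. The Hecke algebra $\HH$ has an $\A$-basis $\{T_w:w\in W\}$, with $(T_s-q)(T_s+1)=0$ for $s\in S$.

For the Kazhdan--Lusztig basis $\{C'_w\}$, the integers $\mu(x,w)$ and the preorder $\le_{LR}$, we follow the conventions of \cite{GL2}. In particular, $C'_s=v^{-1}(T_s+1)$, and $y\le_{LR}s$ whenever $ys<y$. We need two facts from \cite[\S\S2.2--2.3]{KL}.

\begin{proposition}[Kazhdan--Lusztig]\label{kl}
Let $w\in W$ and $s,t\in S$.
\begin{enumerate}
\item[(i)] If $ws<w$, then $C'_wC'_s=\delta C'_w$. Otherwise
\[
C'_wC'_s=C'_{ws}+\sum_{x<w,\ xs<x}\mu(x,w)C'_x .
\]
\item[(ii)] Suppose that $x<w$, $wt<w$ and $xt>x$. Then $\mu(x,w)$ is $1$ if $x=wt$, and is $0$ otherwise. \qed
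\end{enumerate}
\end{proposition}

\subsection{Artin groups}

The Artin group $A=A(X)$ is generated by $\{\sigma_s:s\in S\}$, subject to the relations $\sigma_s\sigma_t\sigma_s\cdots=\sigma_t\sigma_s\sigma_t\cdots$, with $m(s,t)$ factors on each side, for $m(s,t)<\infty$. For $I\subseteq S$, the \emph{standard parabolic subgroup} $A_I$ is generated by the $\sigma_s$ with $s\in I$.

\begin{definition}
Write $g\in A$ as $\sigma_{s_1}^{a_1}\cdots\sigma_{s_n}^{a_n}$, with all $a_i\ne0$ and $s_i\ne s_{i+1}$. The factors $\sigma_{s_i}^{a_i}$ are the \emph{syllables} of this expression. The expression is \emph{minimal} if no expression for $g$ has fewer syllables.
\end{definition}

Any block of consecutive syllables in a minimal expression is again minimal.

\begin{definition}
We call $X$ \emph{admissible} if it is of large type and there are no distinct $r,s,t\in S$ with $m(r,t)=m(s,t)=3$ and $m(r,s)<\infty$.
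\end{definition}

Every graph of extra-large type is admissible.

\section{Generalized Temperley--Lieb algebras}

\subsection{Canonical bases in large type}

Let $\TL=\TL(X)$ be the quotient of $\HH$ by the ideal generated by the sums $\sum_{w\in\gen{s,t}}T_w$ with $3\le m(s,t)<\infty$. Let $\theta:\HH\to\TL$ be the quotient map, and put $b_s=\theta(C'_s)$. The algebra $\TL$ is free over $\A$ \cite{Gra}. It has a canonical basis $\{c_w\}$ \cite{GL1}, indexed by the set $W_c$ of fully commutative elements of $W$ \cite{Ste}. The next result is \cite[Theorem 2.2.3]{GL2}, combined with \cite[Lemma 2.2.2]{GL2}.

\begin{theorem}[Green--Losonczy]\label{gl}
Suppose that $w\in W_c$ and $y\ge_{LR}w$ always imply $y\in W_c$. Then $\theta(C'_w)=c_w$ for $w\in W_c$, and $\theta(C'_w)=0$ for $w\notin W_c$. \qed
\end{theorem}

From now on, $X$ is of large type. Then $W_c$ consists of the elements that have exactly one reduced expression. We identify it with the set of words in $S$ that have no factor $ss$ and no alternating factor $sts\cdots$ of length $m(s,t)$. From now on, ``$ws\in W_c$'' refers to the concatenated word. We make $W_c$ into a tree by joining each nonempty word to the word obtained by deleting its last letter.

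The following description of $\TL$ is known in substance; see \cite[\S3]{Lus} and \cite{Gre}.

\begin{proposition}\label{tree}
Let $w\in W_c$ and $s\in S$. If $w$ ends in $s$, then $c_wb_s=\delta c_w$. Otherwise, $c_wb_s$ is the sum of the $c_y$ over those neighbours $y$ of $w$ that end in $s$.
\end{proposition}

\begin{proof}
Since $X$ is connected, the nonidentity elements with a unique reduced expression form a two-sided cell \cite[Proposition 3.8]{Lus}. This cell contains $S$, and every $y\ne e$ satisfies $y\le_{LR}r$ for some $r\in S$. Also, $\{e\}$ is the top cell. The hypothesis of Theorem \ref{gl} therefore holds.

Apply $\theta$ to Proposition \ref{kl}(i). The assertion is clear if $w=e$ or $w$ ends in $s$, so let $w$ end in $t\ne s$. The term $C'_{ws}$ survives exactly when $ws\in W_c$. Any other surviving term is indexed by a word $x\in W_c$ ending in $s$, so that $xt>x$. By Proposition \ref{kl}(ii), $x$ is $w$ with its last letter deleted, and the coefficient is $1$.
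\end{proof}

\begin{definition}
Let $\phi:A\to\TL^\times$ be the homomorphism given by
\[
\phi(\sigma_s)=\theta(-T_s)=1-vb_s .
\]
For $a\in\Z$, put $\gamma_a=((-q)^a-1)/\delta\in\A$. For $x\in\TL$, write $x(w)$ for the coefficient of $c_w$ in $x$.
\end{definition}

We have $\phi(\sigma_s^a)=1+\gamma_ab_s$, and $\gamma_a\ne0$ for $a\ne0$. Proposition \ref{tree} now gives the rule on which all our calculations rest.

\begin{corollary}\label{rule}
Let $x\in\TL$ and $x'=x\phi(\sigma_s^a)$. If $w$ does not end in $s$, then $x'(w)=x(w)$. If $w$ ends in $s$, then
\[
x'(w)=(-q)^ax(w)+\gamma_a\sum_y x(y),
\]
where $y$ runs over the neighbours of $w$. \qed
\end{corollary}

\subsection{The dihedral case}\label{dih}

In this subsection, $S=\{s,t\}$ and $3\le m=m(s,t)<\infty$. We write $D$ for the Artin group. For $h\in D$ and $1\le k\le m-1$, let $f_k=f_k(h)$ be the coefficient of $\phi(h)$ at the word $sts\cdots$ of length $k$. Put $f_0=1$ and $f_m=0$. By Corollary \ref{rule}, multiplying $h$ on the right by $\sigma_s^a$ (respectively, $\sigma_t^a$) makes the replacement
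\begin{equation}\label{rec}
f_k\longmapsto(-q)^af_k+\gamma_a(f_{k-1}+f_{k+1})
\end{equation}
for odd (respectively, even) $k$ with $1\le k\le m-1$, and fixes the other $f_k$. Our aim is to show that the $f_k$ can vanish in certain patterns only when $h$ is very short.

Define $u_k\in\Z[z]$ by $u_0=0$, $u_1=1$ and $u_{k+1}=zu_k-u_{k-1}$, and let $R=\Z[z]/(u_m)$. This ring has the $\Z$-basis $u_1,\dots,u_{m-1}$, whose products are given by the truncated Clebsch--Gordan rule
\[
u_ju_k=u_{|j-k|+1}+u_{|j-k|+3}+\dots+u_{\min(j+k,\,2m-j-k)-1}.
\]
Thus a product of basis elements is a nonempty sum of basis elements, $u_1$ occurs in $u_ju_k$ only if $j=k$ (and then once), and $u_{m-1}^2=1$. We extend the bar involution $R$-linearly to $R[v,v^{-1}]$, and write $\ii=\sqrt{-1}$. Note that $\delta=0$ and $-q=1$ at $v=\ii$.

\begin{lemma}\label{norm}
Let $f\in R[v,v^{-1}]$. If $f\bar f=0$, then $f=0$. If $f\bar f=1$ and $f$ takes the value $1$ at $v=\ii$, then $f=(-q)^a$ for some $a\in\Z$.
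\end{lemma}

\begin{proof}
The coefficient of $v^0u_1$ in $f\bar f$ is the sum of the squares of the integer coordinates of $f$ in the basis $\{v^nu_k\}$. This proves the first claim. In the second case it gives $f=\pm v^nu_k$, and we then set $v=\ii$.
\end{proof}

Consider the following Burau matrices, with rows and columns indexed by $s,t$:
\[
B(\sigma_s)=\begin{pmatrix}-q&-vz\\0&1\end{pmatrix},\qquad
B(\sigma_t)=\begin{pmatrix}1&0\\-vz&-q\end{pmatrix}.
\]
The next lemma refines the faithfulness of the Burau representation in rank two \cite{Squ,LX}.

\begin{lemma}\label{burau}
These matrices define a homomorphism $B:D\to GL_2(R[v,v^{-1}])$. For $h\in D$, the following hold.
\begin{enumerate}
\item[(i)] If the coefficient of $u_k$ in an entry of $B(h)$ vanishes at $v=\ii$, then it is zero.
\item[(ii)] If the first row of $B(h)$ is $(1,0)$, then $h\in\gen{\sigma_t}$.
\end{enumerate}
\end{lemma}

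\begin{proof}
Take an alternating product of $k\ge1$ of the two matrices. Order its rows so that the letter of the first factor comes first, and its columns so that the letter of the last factor comes first. Induction on $k$ shows that the product is
\begin{equation}\label{alt}
(-v)^k\begin{pmatrix}vu_k&u_{k+1}\\-u_{k-1}&-v^{-1}u_k\end{pmatrix}.
\end{equation}
In $R$ we have $u_m=0$ and $u_{m+1}=-u_{m-1}$. Hence the two alternating products of length $m$ are equal, and each is $-(-v)^mu_{m-1}$ times a permutation matrix. So $B$ is a homomorphism.

Put $v=\ii\xi$ and $E=\operatorname{diag}(1,\ii)$. Then \eqref{alt} equals $\ii(-v)^kEL_kE^{-1}$, where
\[
L_k=\begin{pmatrix}\xi u_k&u_{k+1}\\u_{k-1}&\xi^{-1}u_k\end{pmatrix}.
\]
Let $\Delta\in D$ be the alternating product of $m$ generators. Conjugation by $\Delta$ permutes the two generators, and $\Delta\sigma_s^{-1}$ and $\Delta\sigma_t^{-1}$ are products of generators. So $h$ is a power of $\Delta$ times a positive word, and we may move every alternating factor of length $m$ in that word to the front. Cutting what remains between equal adjacent letters gives the Garside form
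\[
h=\Delta^nh_1\cdots h_l .
\]
Here $h_j$ is an alternating product of $k_j$ generators, $1\le k_j\le m-1$, and the last letter of $h_j$ is the first letter of $h_{j+1}$. The column order for $h_j$ is therefore the row order for $h_{j+1}$. It follows that, up to permuting rows and columns and multiplying entries by fourth roots of unity,
\begin{equation}\label{pos}
B(h)=\xi^Nu_{m-1}^n\,L_{k_1}\cdots L_{k_l},
\end{equation}
where $N$ is the exponent sum of $h$. The entries on the right are nonnegative integer combinations of the elements $\xi^ju_k$. Since $v=\ii$ means $\xi=1$, part (i) follows.

For (ii), we may multiply $h$ by a power of $\sigma_t$ and so assume that $N=0$. Then $\det B(h)=1$, so both diagonal entries of $B(h)$ are $1$. The matrix $L=L_{k_1}\cdots L_{k_l}$ has a zero entry. By positivity its diagonal entries are nonzero, and either every $k_j$ is $1$ or every $k_j$ is $m-1$. So the diagonal entries of $L$ are $\xi^l$ and $\xi^{-l}$ times a power of $u_{m-1}$. The antidiagonal of $B(h)$ contains a zero, so under \eqref{pos} these two entries correspond to the diagonal of $B(h)$. Hence $l=0$. Now $N=mn=0$ gives $h=1$.
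\end{proof}

We relate $B(h)$ to the coefficients $f_k$ by setting
\[
\alpha=\sum_{k\text{ odd}}f_ku_k,\qquad\beta=\sum_{k\text{ even}}f_ku_k,\qquad
P=1+\delta\alpha+z\beta,\qquad Q=z\alpha+\delta\beta,
\]
where the sums run over $1\le k\le m-1$.

\begin{lemma}\label{unit}
The first row of $B(h)$ is $(P,Q)$, and
\begin{equation}\label{star}
Q\bar Q+(1+\delta\alpha)\overline{(1+\delta\alpha)}=1+z^2\alpha\bar\alpha .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{rec}, right multiplication of $h$ by $\sigma_s$ replaces $\alpha$ by $\alpha-vP$ and fixes $\beta$. Right multiplication by $\sigma_t$ replaces $\beta$ by $\beta-vQ$ and fixes $\alpha$. In each case $(P,Q)$ is multiplied on the right by the corresponding Burau matrix. As $(P,Q)=(1,0)$ for $h=1$, the first claim follows.

Now consider
\[
M=\delta(\alpha\bar\alpha+\beta\bar\beta)+z(\alpha\bar\beta+\bar\alpha\beta)+\alpha+\bar\alpha .
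\]
Adding $\eta$ to $\alpha$ changes $M$ by $\eta\bar P+\bar\eta P+\delta\eta\bar\eta$, which is zero for $\eta=-vP$. Likewise, $M$ is unchanged when $-vQ$ is added to $\beta$. So $M=0$ for all $h$. Equation \eqref{star} is a rearrangement of $\delta M=0$.
\end{proof}

\begin{proposition}\label{rank2}
Let $h\in D$.
\begin{enumerate}
\item[(i)] If $f_k(h)=0$ for all even $k\ge2$, then $h\in\gen{\sigma_t}\gen{\sigma_s}$.
\item[(ii)] If $f_k(h)=0$ for all odd $k$, then $h\in\gen{\sigma_t}$.
\item[(iii)] If $m\ge4$ and $f_k(h)=0$ for all odd $k\ge3$, then $h\in\gen{\sigma_t}\gen{\sigma_s}\gen{\sigma_t}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas \ref{unit} and \ref{burau}(ii), the pair $(\alpha,\beta)$ determines the coset $\gen{\sigma_t}h$. The pair attached to $\sigma_s^a\sigma_t^b$ is $(\gamma_a,z\gamma_a\gamma_b)$. We show in each case that $(\alpha,\beta)$ has this form, with $b=0$ in (i) and $a=b=0$ in (ii).

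(i) Here $\beta=0$ and $Q=z\alpha$, so \eqref{star} reads $(1+\delta\alpha)\overline{(1+\delta\alpha)}=1$. Lemma \ref{norm} gives $1+\delta\alpha=(-q)^a$, that is, $\alpha=\gamma_a$.

(ii) Here $\alpha=0$, so \eqref{star} gives $Q\bar Q=0$. Thus $\delta\beta=Q=0$, and $\beta=0$.

(iii) Here $\alpha\in\A$. At $v=\ii$ we have $Q=\alpha(\ii)u_2$. Since $Q$ is an entry of $B(h)$, Lemma \ref{burau}(i) shows that $Q=Fu_2=Fz$ for some $F\in\A$ with $F(\ii)=\alpha(\ii)$. Now \eqref{star} becomes
\[
(F\bar F-\alpha\bar\alpha)(u_1+u_3)=1-(1+\delta\alpha)\overline{(1+\delta\alpha)} .
\]
The right side lies in $\A u_1$, and $u_3$ is a basis element because $m\ge4$. So both sides vanish. As in (i), we obtain $\alpha=\gamma_a$, and we also have $F\bar F=\gamma_a\bar\gamma_a$. If $a=0$, then $F=0$ and $\beta=0$.

Suppose that $a\ne0$. Up to a unit of $\A$, the element $\gamma_a$ is a monic polynomial whose roots are simple and lie on the unit circle. On that circle $F\bar F=|F|^2$, so $F$ vanishes at these roots and $G=F/\gamma_a$ lies in $\A$. We have $G\bar G=1$. Also $G(\ii)=1$, since $F(\ii)=\gamma_a(\ii)=-\ii a\ne0$. By Lemma \ref{norm}, $G=(-q)^b$ for some $b$. Therefore $\delta\beta=Q-z\alpha=z\gamma_a((-q)^b-1)$, and $\beta=z\gamma_a\gamma_b$.
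\end{proof}

\section{Artin groups of large type}

We now return to a graph $X$ of large type and arbitrary finite rank.

\subsection{Statement of results}

Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be admissible, and let $g=\sigma_{s_1}^{a_1}\cdots\sigma_{s_n}^{a_n}$ be a minimal expression with $n\ge1$. Then $\phi(g)(w)\ne0$ for some $w\in W_c$ that ends in $s_n$. In particular, $\phi$ is injective, and the map $\sigma_s\mapsto T_s$ embeds $A$ in $\HH^\times$.
\end{theorem}

The last sentence follows from the first assertion, which shows that $\phi(g)$ is not a scalar for $g\ne1$. Indeed, if $g$ maps to $1$ under $\sigma_s\mapsto T_s$, then $\phi(g)=\pm1$.

A subgroup is \emph{separable} if each element outside it can be kept outside its image in some finite quotient of the group. A group is residually finite when its trivial subgroup is separable.

\begin{theorem}\label{rf}
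If $X$ is admissible, then $A_I$ is separable in $A$ for every $I\subseteq S$. In particular, $A$ is residually finite.
\end{theorem}

\subsection{Branches of the tree}

For $y\in W_c$, the \emph{branch} $\B(y)$ is the set of words in $W_c$ that have $y$ as a prefix. We say that $x\in\TL$ \emph{vanishes} on a set of words if $x(w)=0$ for all $w$ in that set. The lemmas below describe what happens on a branch where $x$ vanishes.

\begin{lemma}\label{zero}
If $x$ vanishes on $\B(y)$ and $y$ does not end in $s$, then $x\phi(\sigma_s^a)$ vanishes on $\B(y)$.
\end{lemma}

\begin{proof}
By Corollary \ref{rule}, the coefficient at $y$ does not change. Every other word of $\B(y)$ has all its neighbours in $\B(y)$.
\end{proof}

\begin{lemma}\label{one}
Suppose that $ws\in W_c$ and that $x$ vanishes on $\B(ws)$. Then $x'=x\phi(\sigma_s^a)$ satisfies $x'(ws)=\gamma_ax(w)$ and vanishes on the rest of $\B(ws)$.
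\end{lemma}

\begin{proof}
The first claim is Corollary \ref{rule}. The rest of $\B(ws)$ is a union of branches $\B(wsr)$ with $r\ne s$, to which Lemma \ref{zero} applies.
\end{proof}

In the next lemma, $D$ and $f_k$ are those of \S\ref{dih} for the ordered pair $(s,t)$. We write $\phi(h)$ for the image of $h\in D$ under $D\to A\to\TL^\times$.

\begin{lemma}\label{block}
Let $s\ne t$ and $m=m(s,t)<\infty$. Suppose that $w$ ends in neither $s$ nor $t$, that $ws\in W_c$, and that $x$ vanishes on $\B(ws)$. For $1\le k\le m-1$, let $w_k$ be $w$ followed by the alternating word $sts\cdots$ of length $k$. Then $w_k\in W_c$. For any $h\in D$, the element $x'=x\phi(h)$ satisfies
\[
x'(w_k)=x(w)f_k(h)
\]
and vanishes on the rest of $\B(ws)$.
\end{lemma}

\begin{proof}
An alternating factor of $w_k$ either lies in $ws$ or lies in the last $k$ letters. So $w_k\in W_c$.

Apply the syllables of $h$ one at a time. The remaining words of $\B(ws)$ form branches $\B(w_kr)$ with $r\notin\{s,t\}$, and by Lemma \ref{zero} their coefficients stay zero. The coefficient at $w$ stays equal to $x(w)$. By Corollary \ref{rule}, the coefficients at the $w_k$ therefore obey \eqref{rec}, with $x(w)$ in place of $f_0$. They are initially zero, so they equal $x(w)f_k(h)$.
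\end{proof}

\subsection{Proof of Theorem \ref{main}}

For $0\le i\le n$, put $x_i=\phi(\sigma_{s_1}^{a_1}\cdots\sigma_{s_i}^{a_i})$. In what follows, an equality involving a letter $s_j$ with $j>n$ is regarded as false.

\begin{definition}
Let $0\le i<n$, and write $s=s_{i+1}$ and $t=s_{i+2}$. A word $w\in W_c$ is an \emph{$i$-tip} if $x_i(w)\ne0$ and the following conditions hold.
\begin{enumerate}
\item[(T1)] We have $ws\in W_c$, and $x_i$ vanishes on $\B(ws)$.
\item[(T2)] If $w$ ends in $t$, then $m(s,t)=\infty$.
\item[(T3)] If $w$ ends in $sp$ for a letter $p$, then $m(s,p)=\infty$ or $m(p,t)=3$.
\end{enumerate}
An \emph{$n$-tip} is a word $w$ that ends in $s_n$ and satisfies $x_n(w)\ne0$.
\end{definition}

Condition (T3) is needed only to accommodate the label $3$.

\begin{proof}[Proof of Theorem \ref{main}]
The empty word is a $0$-tip, and we want an $n$-tip. So it is enough to start from an $i$-tip $w$ with $i<n$ and to produce a $j$-tip for some $j>i$. Write $s=s_{i+1}$ and $t=s_{i+2}$.

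\smallskip
\noindent\emph{Case 1: either $s_{i+3}\ne s$ or $m(s,t)=\infty$.}
We claim that $ws$ is an $(i+1)$-tip. By Lemma \ref{one}, $x_{i+1}(ws)\ne0$, which suffices if $i+1=n$. Otherwise, the next two letters are $t$ and $s_{i+3}$.

The word $wst$ can fail to lie in $W_c$ only if $w$ ends in $t$ and $m(s,t)<\infty$. This is excluded by (T2) for $w$, so Lemma \ref{one} gives (T1) for $ws$. Condition (T2) for $ws$ is the hypothesis of this case. Finally, if $ws$ ends in $ts$, then $m(s,t)=\infty$ by (T2) for $w$. This gives (T3).

\smallskip
\noindent\emph{Case 2: $s_{i+3}=s$ and $m=m(s,t)<\infty$.}
Let $j\ge i+3$ be maximal such that $s_{i+1},\dots,s_j\in\{s,t\}$, and put
\[
h=\sigma_{s_{i+1}}^{a_{i+1}}\cdots\sigma_{s_j}^{a_j}\in D .
\]
This expression is minimal in $D$, since a shorter one would shorten the expression for $g$. It has at least three syllables, so Proposition \ref{rank2}(i) and (ii) show that $f_k(h)\ne0$ for some even $k\ge2$, and also for some odd $k$.

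If $m\ge4$, then $f_k(h)\ne0$ for some odd $k\ge3$. For $j-i\ge4$ this follows from Proposition \ref{rank2}(iii). For $j-i=3$, it follows from \eqref{rec} that $f_3(h)=\gamma_{a_{i+1}}\gamma_{a_{i+2}}\gamma_{a_{i+3}}\ne0$.

By (T1) and (T2), the word $w$ ends in neither $s$ nor $t$, so Lemma \ref{block} applies. Thus $x_j(w_k)\ne0$ whenever $f_k(h)\ne0$. If $j=n$, we choose such a $k$ for which $w_k$ ends in $s_n$, and $w_k$ is an $n$-tip.

Suppose that $j<n$, and put $r=s_{j+1}\notin\{s,t\}$. Lemma \ref{block} shows that $x_j$ vanishes on $\B(w_kr)$ whenever $w_kr\in W_c$. There are three possibilities.

(a) \emph{Either $s_{j+2}\ne t$ or $m(r,t)=\infty$.} Choose an even $k\ge2$ with $f_k(h)\ne0$. Then $w_k$ ends in $st$, and $s\ne r$. Hence $w_kr\in W_c$, and (T3) is vacuous. Condition (T2) is the hypothesis of (a). So $w_k$ is a $j$-tip.

(b) \emph{We have $s_{j+2}=t$, $m(r,t)<\infty$ and $m\ge4$.} Choose an odd $k\ge3$ with $f_k(h)\ne0$. Then $w_k$ ends in $ts$. Hence $w_kr\in W_c$, and both (T2) and (T3) are vacuous. So $w_k$ is a $j$-tip.

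(c) \emph{We have $s_{j+2}=t$, $m(r,t)<\infty$ and $m=3$.} The only odd index is $k=1$, so $x_j(ws)\ne0$. For the word $ws$, condition (T2) is vacuous, and (T3) holds because $m(s,t)=3$. It remains to show that $wsr\in W_c$.

This is clear if $m(r,s)=\infty$. Otherwise all three labels on $\{r,s,t\}$ are finite, and admissibility gives $m(r,s)\ge4$ and $m(r,t)\ge4$. By (T3) for $w$, the word $w$ does not end in $sr$. So the longest suffix of $wsr$ that alternates in $r$ and $s$ has length at most $3$, and $wsr\in W_c$. Thus $ws$ is a $j$-tip.
\end{proof}

\subsection{Finite quotients}

To prove Theorem \ref{rf}, we replace the tree by a finite graph that agrees with it near $e$. The graphs we use are of the kind employed by Crisp and Paris \cite{CP} to map Artin groups to simply laced ones. The way we complete them is modelled on M.~Hall's argument for free groups \cite{Hal}.

\begin{definition}
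Consider a locally finite graph with one uncoloured vertex $e$, whose other vertices are coloured by $S$ so that adjacent vertices have different colours. An \emph{$\{s,t\}$-component} is a connected component of the subgraph spanned by the vertices of colours $s$ and $t$. The graph is a \emph{string graph} if, whenever $m=m(s,t)<\infty$, each $\{s,t\}$-component is either a path with $m-1$ vertices (a \emph{string}) or, when $m$ is even, a single vertex.
\end{definition}

Colour each nonempty word of $W_c$ by its last letter. Then the tree is a string graph, and for $m(s,t)<\infty$ all its $\{s,t\}$-components are strings, of the form $\{w_1,\dots,w_{m-1}\}$ in Lemma \ref{block}.

\begin{lemma}\label{module}
Let $V$ be the free $\A$-module on the vertices of a string graph. For a vertex $y$, let $yb_s$ be $\delta y$ if $y$ has colour $s$, and let it be the sum of the neighbours of $y$ of colour $s$ otherwise. This makes $V$ a right $\TL$-module.
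\end{lemma}

\begin{proof}
Clearly $b_s^2=\delta b_s$ on $V$. So, for $s\ne t$, the operators $b_s$ and $b_t$ give an action of the Hecke algebra of the infinite dihedral group. In that algebra, let $C_k$ be the Kazhdan--Lusztig basis element of the word $sts\cdots$ of length $k$. It equals $v^{-k}\sum T_y$, summed over all $y$ less than or equal to that word. We have $C_1=C'_s$, $C_2=C'_sC'_t$ and $C_{k+1}=C_kC'_p-C_{k-1}$ for $k\ge2$, where $p$ is the next letter.

Let $Z$ be the adjacency operator of the subgraph spanned by the colours $s$ and $t$. For $x\in V$, the vector $xb_s$ is supported on colour $s$. Moreover, $b_t$ agrees with $Z$ on vertices of colour $s$, and $b_s$ agrees with $Z$ on vertices of colour $t$. Hence $xC_k=(xb_s)u_k(Z)$.

Suppose that $m=m(s,t)<\infty$. A path with $m-1$ vertices has characteristic polynomial $u_m$, and $u_m(0)=0$ when $m$ is even. So $u_m(Z)=0$, and $C_m$ acts as zero. The same is true with $s$ and $t$ exchanged. The difference of these two relations is the braid relation, and either of them is then the defining relation of $\TL$.
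\end{proof}

\begin{lemma}\label{finite}
For each $n\ge1$, there is a finite string graph that contains the words of $W_c$ of length at most $n$, with their colours, and in which each word of length less than $n$ has the same neighbours as in the tree.
\end{lemma}

\begin{proof}
Start with the finite subgraph of the tree formed by the words of length at most $n$, the edges between them, and all strings that contain one of them. For $m(s,t)<\infty$, each of its $\{s,t\}$-components is a string or a single vertex. Add isolated vertices until there are exactly $N$ vertices of each colour, where $N$ is divisible by $(m-1)/2$ for every odd label $m$.

Let $m=m(s,t)$ be odd. An $\{s,t\}$-string has $(m-1)/2$ vertices of each colour. So the vertices that form an $\{s,t\}$-component on their own are equally divided between the two colours, and the number of each colour is a multiple of $(m-1)/2$. Join them up into new strings.

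This operation does not affect the components for any other pair of colours, so we may carry it out for every odd label. No new edge meets a word of length at most $n$, because each nonempty such word already lies in all of its strings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rf}]
Let $g\notin A_I$. Take a minimal expression for $g$, with $n$ syllables, and write $g=g'g''$, where $g''$ is the longest final block of syllables whose letters lie in $I$. Then $g'$ has a nonempty minimal expression whose last letter $r$ is not in $I$. By Theorem \ref{main}, $\phi(g')(w)\ne0$ for some $w$ ending in $r$. By Corollary \ref{rule}, $f=\phi(g)(w)$ equals $\phi(g')(w)$, and so is nonzero.

Let $V$ be the module of the finite string graph in Lemma \ref{finite}. After $i$ syllables have been applied to $e$, only words of length at most $i$ can occur. So the vector $e\phi(g)\in V$ is computed exactly as in the tree, and its coefficient at $w$ is $f$. On the other hand, $\phi(\sigma_s)$ changes only the coefficients at vertices of colour $s$. Hence $e\phi(g_1)$ has coefficient $0$ at $w$ for every $g_1\in A_I$.

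Choose a positive integer $v_0$ with $f(v_0)\ne0$, and a prime $\ell$ that divides neither $v_0$ nor the numerator of $f(v_0)$. Setting $v=v_0$ and reducing modulo $\ell$ gives a representation of $A$ on a finite vector space. In this representation, the image of $g$ does not lie in the image of $A_I$. The case $I=\emptyset$ gives residual finiteness.
\end{proof}

\begin{remark}
Admissibility is used only in Case 2(c) of the proof of Theorem \ref{main}. For a triangle with labels $3,3,m$, the branch that we follow can be forced along an alternating word until it leaves $W_c$. We do not know whether the theorems hold for these graphs.
\end{remark}

We end with two applications. Recall that the \emph{pure Artin group} is the kernel $K$ of the natural map $A\to W$. Part (ii) below uses the congruence argument that Marin \cite{Mar} applied in spherical type.

\begin{corollary}
Let $X$ be admissible.
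\begin{enumerate}
\item[(i)] Every surjective endomorphism of $A$ is an automorphism.
\item[(ii)] The group $K$ is residually torsion-free nilpotent and bi-orderable.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) holds for every finitely generated residually finite group, by Malcev's theorem.

For (ii), let $K_j$ be the group of all $g\in K$ with $\phi(g)\in1+(v-1)^j\TL$. Setting $v=1$ turns $\HH$ into $\Z W$, and elements of $K$ have even exponent sum, so $K_1=K$. We have $[K_i,K_j]\subseteq K_{i+j}$, and $K_j/K_{j+1}$ embeds in the free abelian group $\TL/(v-1)\TL$. Since $\phi$ is injective and $\TL$ is free over $\A$, the $K_j$ intersect trivially.

Each $K/K_j$ is thus torsion-free nilpotent, which proves the first claim. For the second, order each $K_j/K_{j+1}$, and call $g\in K_j\setminus K_{j+1}$ positive if its image in that quotient is positive. The series is central, so this order is invariant on both sides.
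\end{proof}

\end{document}
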